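\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vp}{{\varphi}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The corona theorem for subsets of chord-arc curves]{Weighted $\ve$-approximation and the corona theorem for complements of arbitrary subsets of chord-arc curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

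\begin{abstract}
Let $\Gamma$ be a chord-arc curve, for instance a Lipschitz graph of any slope, and let $E$ be any closed proper subset of $\Gamma$. We prove the corona theorem for bounded analytic functions on the complement of $E$, with bounds independent of $E$. This was known when $\Gamma$ is a line (Garnett and Jones), when $\Gamma$ is sufficiently smooth, and when $E$ is an Ahlfors regular subset of a Lipschitz graph. The main step is an $\ve$-approximation theorem in which the gradient of the approximant is integrated against an analytic weight and is controlled by the values of that weight on $E$ alone. No regularity, density or capacity condition is imposed on $E$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega$ be a domain in the Riemann sphere $\widehat\C$. The \emph{corona theorem} holds for $\Omega$ if, whenever $f=(f_1,\dots,f_n)$ is analytic on $\Omega$ and
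\begin{equation}\label{data}
0<\delta\le |f(z)|\le 1,\qquad z\in\Omega,
\end{equation}
there are $u_1,\dots,u_n\in H^\infty(\Omega)$ such that
\begin{equation}\label{bezout}
f\cdot u=f_1u_1+\dots+f_nu_n=1 .
\end{equation}
Carleson [Ca1] proved it for the disc. Varopoulos [Va] introduced \emph{$\ve$-approximation} in connection with that theorem. A bounded harmonic function $f$ on a plane open set is $\ve$-approximable if there is a smooth $g$ such that $|f-g|<\ve$ and $|\nabla g|\,dA$ is a Carleson measure. Chapter VIII of [Ga1] proves that such $g$ exist in the half-plane and deduces the corona theorem.

The geometry behind $\ve$-approximation is now well understood. Hofmann, Martell and Mayboroda [HMM] proved that it holds in the complement of every uniformly rectifiable set, and Garnett, Mourgoglou and Tolsa [GMT] proved the converse. Garnett [Ga2] then removed Ahlfors regularity. Under corkscrew and capacity density conditions, he showed that $\ve$-approximation holds on $\Omega$ exactly when $\partial\Omega$ is \emph{contained} in the uniformly rectifiable boundary of a subdomain.

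Passing from a set to an arbitrary subset has been much harder for the corona problem. Carleson [Ca2] solved it for complements of homogeneous, that is Ahlfors regular, subsets of a line; see also Jones and Marshall [JM]. Garnett and Jones [GJ] treated all closed subsets of a line, the Denjoy domains, using reflection symmetry. Their theorem was transferred to subsets of $C^{1+\alpha}$ curves by Moore [Mo], and to subsets of certain other smooth curves by Enr\'\i quez-Salamanca and Gonz\'alez [EG]. For Lipschitz graphs, NewDelman [Ne] and, in unpublished work, Jones proved the theorem when the subset is homogeneous. A different class, the complements of certain square Cantor sets, was treated by Handy [Ha].

A Jordan curve $\Gamma\subset\widehat\C$ is \emph{chord-arc} with constant $M$ if, in the spherical metric, any two of its points are joined by a subarc whose length is at most $M$ times their distance. This class is M\"obius invariant, with control of the constant. Its members through $\infty$ are the images of $\R$ under bi-Lipschitz homeomorphisms of the plane; see [JK], [Tu] and [Zi]. Every Lipschitz graph is an example.

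\begin{theorem}\label{thm1}
Let $\Gamma$ be a chord-arc curve with constant $M$, let $E\subsetneq\Gamma$ be closed, and let $\Omega=\widehat\C\setminus E$. If $f$ is analytic on $\Omega$ and satisfies \eqref{data}, then \eqref{bezout} has an analytic solution with $|u|\le C(M,n,\delta)$ on $\Omega$.
\end{theorem}

Thus the corona theorem holds on every image of a Denjoy domain under a bi-Lipschitz map of the plane. The proof does not use [GJ].

Theorem \ref{thm1} follows from a weighted form of $\ve$-approximation. Suppose $\infty\in\Gamma$, let $D_\pm$ be the components of $\C\setminus\Gamma$, and let $E\subset\Gamma\cap\C$ be compact. Write $E^1(\Omega)$ for the functions analytic on $\C\setminus E$ that lie in the Smirnov classes $E^1(D_+)$ and $E^1(D_-)$. Such a function $\vp$ has nontangential limits $\vp_\pm$, and we put
$$\|\vp\|_E=\int_E(|\vp_+|+|\vp_-|)\,ds .$$

\begin{theorem}\label{thm2}
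Let $\Gamma$ and $E$ be as just described. Let $f:\Omega\to\C^n$ be analytic with $|f|\le1$, let $\vp\in E^1(\Omega)$ take values in $\C^\nu$, and let $0<\ve<1$. Then there is $g\in C^\infty(\Omega)$ such that $|f-g|<\ve$ and
\begin{equation}\label{main}
\int_\Omega|\vp|\,|\nabla g|\,dA\le C(M,n,\nu,\ve)\,\|\vp\|_E .
\end{equation}
\end{theorem}

The function $g$ depends on $\vp$. With $\Gamma$ in place of $E$ on the right side, \eqref{main} would follow at once from ordinary $\ve$-approximation. To see the difference, let $E\subset\R$ consist of two intervals of radius $r$ centered at $\pm1$, and let
$$\vp(z)=((z-1)^2-r^2)^{-1/2}-((z+1)^2-r^2)^{-1/2}.$$
Then $\|\vp\|_E\le C$, but $\int_\R|\vp|\approx\log(1/r)$. The loss occurs because $\vp$ is the Cauchy integral of a measure that concentrates through many scales without cancellation. We must show that $f$ cannot vary much where this happens.

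In Section 2 we deduce Theorem \ref{thm1} from Theorem \ref{thm2}. Sections 3, 4 and 5 contain general facts on Cauchy integrals. In Section 6 we divide the plane into regions $D_R$, each with a constant $c_R$, by a stopping time driven by the jumps of $\vp$ and $\vp\otimes f$ across $\Gamma$. In Section 7 we show that, inside one region, the jump of $\vp\otimes(f-c_R)^{\otimes2}$ cannot concentrate through many more than $L$ generations if $\vp$ is at most $e^L$ times as large. In Section 8 unique continuation gives $L\lesssim C_0^{\,d}$ at a distance of $d$ scales from a place where $f-c_R$ is substantial on both sides of $\Gamma$. The algebra structure of $H^\infty$ gives decay faster than any prescribed power of $2^{-d}$, and the two estimates together prove Theorem \ref{thm2}. The argument uses that $\Gamma$ has only two sides, and we make no claim about general Ahlfors regular curves.

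The duality in Section 2 is of the kind used in Wolff's proof of the corona theorem [Ga1]. The organization by generations of stopping intervals follows [GMT] and [Ga2]. Measuring the cancellation in a vector measure by the defect in the triangle inequality is a known device; see [ASW]. The idea that, near concentrated mass, a quotient of Cauchy integrals is close to the quotient of the measures goes back to Poltoratski [Po].

\section{Proof of Theorem 1.1}

Assume Theorem \ref{thm2}. After a M\"obius transformation, $\infty\in\Gamma\setminus E$. By Montel's theorem we may suppose $E$ is a finite union of disjoint nondegenerate closed arcs. Let $\Theta$ map $\Omega$ conformally onto a bounded domain $\Omega'$ with analytic boundary curves.

If $z\in\Gamma\setminus E$ is near an endpoint $p$ of $E$, the theorems of Koebe and Beurling give $|\Theta'(z)|=O(|z-p|^{-1/2})$. So $\Theta(D_\pm)$ have rectifiable boundaries. By the theorem of F. and M. Riesz, for every $h\in H^\infty(\Omega')$ the function $(h\circ\Theta)\Theta'$ lies in $E^1(\Omega)$ and has norm $\int_{\partial\Omega'}|h|\,ds$. Both sides of \eqref{main} are therefore conformally invariant, and we work on $\Omega'$.

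Let $\psi=(\psi_1,\dots,\psi_n)$ be analytic near $\overline{\Omega'}$, and put $\vp=(\psi_jf_k-\psi_kf_j)_{j,k}$ and $a_0=\bar f/|f|^2$. If $f\cdot v=0$, then $\psi\cdot v=\sum\vp_{jk}a_{0,k}v_j$, so that
\begin{equation}\label{wedge}
|\psi\cdot v|\le\delta^{-1}|\vp||v| .
\end{equation}
Take $g$ from Theorem \ref{thm2} with $\ve=\delta/2$, and put $a=\bar g/(\bar g\cdot f)$. Then $f\cdot a=1$, $|a|\le C$ and $|\bar\partial a|\le C|\nabla g|$. Apply Stokes' theorem to $\psi\cdot a\,dz$ on $\{\dist(z,\partial\Omega')>r\}$, use \eqref{wedge} with $v=a-a_0$ and with $v=\bar\partial a$, and let $r\to0$. We get
$$\Bigl|\int_{\partial\Omega'}\psi\cdot a_0\,dz\Bigr|\le C\int_{\partial\Omega'}|\vp|\,ds+C\int_{\Omega'}|\vp||\nabla g|\,dA\le C\int_{\partial\Omega'}|\vp|\,ds,$$
with $C=C(M,n,\delta)$.

By the Hahn--Banach theorem there are $h_{jk}\in L^\infty(\partial\Omega')$, bounded by $C$, such that $\int\psi\cdot a_0\,dz=\sum\int h_{jk}\vp_{jk}\,dz$ for all $\psi$. Thus
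$$u_j=a_{0,j}-\sum_k(h_{jk}-h_{kj})f_k$$
annihilates every $\psi_j\,dz$, and so it is the boundary value of a function in $H^\infty(\Omega')$ [Fi]. Clearly $f\cdot u=1$ and $|u|\le C$. \qed

\section{Three lemmas}

From now on constants may depend on $M$, $n$ and $\nu$. Fix a bi-Lipschitz homeomorphism $\rho$ of $\C$ with $\rho(\R)=\Gamma$, and label $D_\pm=\rho(\{\pm y>0\})$. For an interval $I\subset\R$, $tI$ is the concentric interval of length $t|I|$. Put
$$B(I)=\rho\bigl(I\times(-|I|,|I|)\bigr),\qquad [G]_I=\Bigl(\fint_{B(I)}|G|^{3/2}dA\Bigr)^{2/3},\qquad\|G\|_I=|I|\,[G]_I .$$
For a dyadic interval $Q$, put $W_Q^\pm=\rho(\overline Q\times\pm[|Q|/2,|Q|])$ and $W_Q=W_Q^+\cup W_Q^-$. Note that $\osc_{W_Q}$ compares values on both sides of $\Gamma$. Functions may be vector valued. We use the maximal functions
$$NG(x)=\sup_{Q\ni x}\sup_{W_Q}|G|,\qquad\NN G(x)=\sup_{I\ni x}[G]_I ,$$
and we write $\mathsf M$ for the Hardy--Littlewood operator.

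If $G$ is analytic off $\Gamma$, then $\sup_{W_Q}|G|\lesssim[G]_{3Q}$. Conversely, the area of $\{|G|>t\}\cap B(I)$ is at most $C|\{NG>t\}\cap5I|^2$, and hence $\NN G\lesssim(\mathsf M(NG)^{3/4})^{4/3}$.

For $\kappa\in L^1(\R)$ write $\kappa(I)=\int_I\kappa$ and
$$\CC\kappa(z)=\int\frac{\kappa(x)\,dx}{\rho(x)-z}.$$
We call $\kappa$ the \emph{density} of $\CC\kappa$. We use the following standard facts.

\smallskip
(A) In $D_\pm$, harmonic measure $\omega$ and arclength are $A_\infty$ equivalent at every scale, and the usual comparison between Green's function and harmonic measure holds. If $G\in E^1(D_\pm)$, then $NG\in L^1$ and $G=\CC\kappa$, where $\int\kappa=0$ and $|\kappa|\approx|G_+-G_-|\circ\rho$. See [JK].

\smallskip
(B) $N\CC$, and so $\NN\CC$, is bounded on $L^2$ [Da]. Suppose $|a|\le1_I$ and $\int a=0$. Then $\NN\CC a\lesssim(|I|/\dist(\cdot,I))^{4/3}$ off $3I$, so $\int(\NN\CC a)^p\lesssim|I|$ for $4/5\le p\le1$. By the atomic decomposition [St], $\|\NN\CC\kappa\|_1\lesssim\|\kappa\|_{H^1(\R)}$.

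\smallskip
(C) If $h$ is Lipschitz and vanishes off $I$, and $H$ is analytic on $B(I)$, then
\begin{equation}\label{flux}
\Bigl|\int h\kappa\Bigr|\lesssim\Lip(h)\int_{B(I)}|\CC\kappa-H|\,dA\lesssim\Lip(h)\,|I|\,\|\CC\kappa-H\|_I .
\end{equation}
To see this, extend $h$ to a Lipschitz function vanishing off $B(I)$, and use $\bar\partial\CC\kappa=-\pi\rho_*(\kappa\,dx)$.

\smallskip
To cut sharply at the ends of an interval $J$ we use the stronger norm
$$\|G\|_J^*=\sup\bigl\{(|J|/|I|)^{1/3}\|G\|_I:\ \overline I\cap\partial J\ne\emptyset,\ |I|\le10^5|J|\bigr\}\ \ge\ \|G\|_J .$$
For $G=\CC\kappa$ put $G_J=\CC\bigl((\kappa-\fint_J\kappa)1_J\bigr)$. With $t=\dist(x,\partial J)$, put
$$\xi_J(x)=\min\bigl\{(|J|/t)^{2/3},(|J|/t)^{4/3}\bigr\}+1_{(3J)^\circ}(x)\,\NN\CC1_J(x).$$
Then $\xi_J$ is lower semicontinuous, $\xi_J\ge1$ on $\overline J$, and $\int\xi_J^p\lesssim|J|$ for $4/5\le p\le1$.

\begin{lemma}\label{cut}
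Let $G=\CC\kappa$ and $\alpha=\|G\|_J^*/|J|<\infty$.
\begin{itemize}
\item[(a)] If $|h|\le1$ and $\Lip(h)\le1/|J|$ on $J$, then for $0<r\le1$,
$$\Bigl|\int_Jh\kappa\Bigr|\lesssim r^{-1}\|G\|_J+r^{1/3}\|G\|_J^*.$$
\item[(b)] $N(G_J-G1_{B(J)})+\NN(G_J-G1_{B(J)})\lesssim\alpha\xi_J$, and $\int_{\partial B(J)}|G|\,ds\lesssim\|G\|_J^*$.
\item[(c)] If $\overline I\cap\partial J\neq\emptyset$ and $|I|\le10^5|J|$, then $[G]_I\lesssim\alpha\inf_{\overline I}\xi_J$.
\item[(d)] If $I\not\subset J$, then $[G1_{B(J)}]_I+[G_J]_I\lesssim\alpha\inf_{\overline I}\xi_J$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $1_J$ as a sum of one function with Lipschitz constant $C/(r|J|)$ and of bumps adapted to the intervals of length $2^{-i}r|J|$, $i\ge1$, at the two ends of $J$. Apply \eqref{flux} to each term.

(b) Let $t(z)=\dist(z,\rho(\partial J))$. In the coordinates $z=\rho(x+iy)$, mollify $1_{B(J)}$ at scale $|y|/4$ to get a function $\vartheta$. It equals $1_{B(J)}$ outside a set on which $|y|\approx t\lesssim|J|$. On that set $|\nabla\vartheta|\lesssim1/t$ and $|G|\lesssim\alpha(|J|/t)^{2/3}$. This gives the estimate on $\partial B(J)$.

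The distribution $\bar\partial(\vartheta G)$ has no part supported on $\rho(\partial J)$, because $\|G\|_I\to0$ as $I$ shrinks to an endpoint. So $\vartheta G-G_J$ is the sum of $(\fint_J\kappa)\,\CC1_J$ and the area Cauchy transform of $G\bar\partial\vartheta$. By (a), $|\fint_J\kappa|\lesssim\alpha$. Since $|G\bar\partial\vartheta|\lesssim\alpha|J|^{2/3}t^{-5/3}$, we get
$$|G_J-G1_{B(J)}|\lesssim\alpha|\CC1_J|+\alpha(|J|/t)^{2/3}.$$
The measure $\bar\partial(\vartheta G-G_J)$ has total mass zero and variation $\lesssim\alpha|J|$. Hence the left side is also $\lesssim\alpha(|J|/t)^2$ off $B(3J)$. These two bounds give (b).

(c) Here $[G]_I\le\alpha(|J|/|I|)^{2/3}$, and $\dist(\cdot,\partial J)\le|I|$ on $\overline I$.

(d) The first term vanishes unless $\overline I$ meets $\partial J$. If $|I|\le|J|$, use (c). Otherwise it is at most $\alpha(|J|/|I|)^{4/3}$. The second term is then controlled by (b).
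\end{proof}

If $Z$ is supported in an interval $I'$ of some dyadic system, let $Z^*(x)$ be the supremum of $|\fint_PZ|$ over the dyadic $P$ with $x\in P\subset I'$.

\begin{lemma}\label{weak}
If $\lambda\ge|\fint_{I'}Z|$, then
$$|\{\NN\CC Z>\lambda\}|\lesssim\int_{I'}\min\bigl\{(Z^*/\lambda)^2,(Z^*/\lambda)^{4/5}\bigr\}.$$
\end{lemma}

\begin{proof}
For $j\ge0$, take the maximal dyadic $P\subset I'$ having a half on which the mean of $Z$ exceeds $2^j\lambda$ in modulus. Their total length is at most $2|\{Z^*>2^j\lambda\}|$. Averaging $Z$ over them gives $Z^{(j)}$, with $|Z^{(j)}|\le\min(Z^*,2^j\lambda)$ and $Z^{(j)}\to Z$ in $L^1$. The difference $Z^{(j+1)}-Z^{(j)}$ is supported on these $P$ and has mean zero on each. Apply (B) in $L^2$ to $Z^{(0)}$, and in $L^{4/5}$ to the differences.
\end{proof}

\begin{lemma}\label{minmod}
Let $v\ge0$ be superharmonic on $D_+$, and put $v_Q=\min_{W_Q^+}v$. There is $C_0=C_0(M)\ge2$ such that:
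\begin{itemize}
\item[(a)] $v_{Q'}\le C_0v_Q$ if $W^+_{Q'}$ meets $W_Q^+$. Also $\fint_\Delta v\le C_0v_Q$ for each disc $\Delta$ of radius $c|Q|$ centered in $W_Q^+$.
\item[(b)] Given $\theta>0$, there is $t=t(M,\theta)$ such that the dyadic $Q'\subset Q$ with $v_{Q'}>tv_Q$ cover a set of measure at most $\theta|Q|$.
\end{itemize}
The same holds for $D_-$.
\end{lemma}

\begin{proof}
Part (a) is the weak Harnack inequality. For (b), let $Q_i$ be finitely many disjoint such intervals, and let $u_i$ be the harmonic measure of $W^+_{Q_i}$ in $D_+\setminus W^+_{Q_i}$, extended by $1$. By the maximum principle $u_i\lesssim\omega(\cdot,\rho(Q_i))$. So $\sum u_i\lesssim1$, and then $tv_Q\sum u_i\lesssim v$. On $W_Q^+$ we have $u_i\gtrsim\omega(\cdot,\rho(Q_i))$ by (A). At a point of $W_Q^+$ where $v=v_Q$, we conclude that $\omega(\cdot,\bigcup\rho(Q_i))\lesssim1/t$. Now use the $A_\infty$ property.
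\end{proof}

\section{Two-sided intervals}

The maximal function of a Cauchy integral is controlled by intervals where that integral is nonconstant and is large on \emph{both} sides of $\Gamma$. Call a family $\FF$ of intervals \emph{$A$-Carleson} if $\sum_{I\in\FF,\,I\subset P}|I|\le A|P|$ for every interval $P$.

\begin{lemma}\label{two}
Let $G=\CC\kappa$ with $\NN G\in L^1$, and let $0\le V\in L^1$. There are a $C$-Carleson family $\FF$ of dyadic intervals and numbers $\lambda_Q>0$ such that
$$\|\NN G\|_1\lesssim\|\kappa\|_1+\|V\|_1+\sum_{Q\in\FF}\lambda_Q|Q| .$$
For each $Q\in\FF$ the three numbers $\osc_{W_Q}G$ and $\sup_{W_Q^\pm}|G|$ exceed $\lambda_Q$, and there is $x\in Q$ with $\NN G(x)\le C\lambda_Q$ and $V(x)\le\lambda_Q$.
\end{lemma}

\begin{proof}
Let $o_1(Q)=\osc_{W_Q}G$, let $o_2(Q)$ be the least of the three numbers, and let $O_i(x)=\sup_{Q\ni x}o_i(Q)$. Put $A=\|\NN G\|_1$ and $G^\#=(\mathsf M(\NN G)^{1/2})^2$. Then $O_2\le O_1\lesssim\NN G\le G^\#$ and $\|G^\#\|_1\lesssim A$. Below $\lambda$ runs over $2^{\mathbb Z}$.

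\emph{Step 1: $A\lesssim\|O_1\|_1$.} Apply \eqref{flux} to a bump on $I=(x-r,x+r)$, with the constant $H=G(\rho(x+ir))$. Split $B(I)$ at $|y|=\theta|I|$, and use H\"older's inequality on the part near $\Gamma$. This bounds the smooth maximal function of $\kappa$ by
$$C\theta^{1/3}\NN G+C_\theta(\mathsf M O_1^{1/2})^2 .$$
By (B), $A\le C\theta^{1/3}A+C_\theta\|O_1\|_1$. Take $\theta$ small.

\emph{Step 2: $A\lesssim\|O_2\|_1+\|\kappa\|_1$.} For each $\lambda$ consider the maximal $Q$ with $o_1(Q)>\lambda$. By Step 1, $\sum_\lambda\sum_Q\lambda|Q|\gtrsim A$. Those $Q$ contained in $\{G^\#>C_1\lambda\}$ contribute at most $CA/C_1$. We fix $C_1$ large and discard them.

For a remaining $Q$ we have $\fint_{tQ}(\NN G)^{1/2}\lesssim\lambda^{1/2}$ for all $t\ge1$, and on one side, say the positive one, $\sup_{W_Q^+}|G|\ge\lambda/2$. Let $u$ be the Poisson integral of $\log^+(|G_+|/\lambda)$ in $D_+$. By (A), $u\lesssim1$ on $W_Q^+$. The function $v=u-\log(|G|/\lambda)$ is nonnegative and superharmonic, and $v_Q\lesssim1$. By Lemma \ref{minmod}(b), for $x$ in half of $Q$,
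$$\sup_{W^+_{Q'}}|G|\ge3c\lambda\qquad\text{whenever }x\in Q'\subset Q,$$
where $0<c<1$.

Fix such an $x$ at which the nontangential limits exist. If $o_1(Q')>c\lambda$ for all these $Q'$, then $|\kappa(x)|\gtrsim\lambda$. Otherwise let $Q''$ be the largest of them with $o_1(Q'')\le c\lambda$. Then $|G|\ge2c\lambda$ on all of $W_{Q''}$. The parent $Q'$ of $Q''$ lies in $Q$, and $W^\pm_{Q'}$ meets $W^\pm_{Q''}$. Hence $o_2(Q')>c\lambda$.

Thus $O_2+|\kappa|\gtrsim\lambda$ on half of $Q$. Summing over $Q$ and $\lambda$ proves Step 2.

\emph{Step 3.} For each $\lambda$ take the maximal $Q$ with $o_2(Q)>\lambda$, and discard those contained in $\{G^\#>C_2\lambda\}\cup\{V>\lambda\}$. The discarded intervals contribute at most $CA/C_2+C\|V\|_1$ to $\sum\lambda|Q|$. Fix $C_2$ large. Let $\FF$ consist of the remaining intervals, and let $\lambda_Q$ be the largest $\lambda$ for which $Q$ remains.

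Only the Carleson condition is left. If $P,Q\in\FF$ and $Q\subsetneq P$, then $\lambda_Q>\lambda_P$. Those $Q$ with $\lambda_Q=\lambda$ are disjoint and lie in $P\cap\{\NN G\ge c\lambda\}$, a set of measure $\lesssim(\lambda_P/\lambda)^{1/2}|P|$. Sum over $\lambda$.
\end{proof}

\section{The defect of a vector measure}

Fix two dyadic systems such that every interval $I$ lies in a member $I'$ of one of them with $|I'|\le8|I|$. For $Y\in L^1(\R)$ and a dyadic $P$ with halves $P_1,P_2$, put
$$\Def(Y)=\int|Y|-\Bigl|\int Y\Bigr|,\qquad\df(P)=|Y(P_1)|+|Y(P_2)|-|Y(P)|\ge0 .$$
In each system $\sum_P\df(P)\le\Def(Y)$. Define
$$\gamma(Y,I)=\sum_{P\subset I'}(|P|/|I'|)^{1/3}\df(P).$$
Choose a unit vector $e$ with $\langle Y(I'),e\rangle=|Y(I')|$. The functional
$$\psi(h)=\Bigl|\int hY\Bigr|-\re\Bigl\langle\int hY,e\Bigr\rangle$$
is nonnegative and sublinear, and $\psi(1_{P_1})+\psi(1_{P_2})=\psi(1_P)+\df(P)$.

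Let $h\ge0$ satisfy $|h(x)-h(x')|\lesssim(|x-x'|/|I|)^{1/3}$. For a dyadic $S$, with $\hat P$ denoting the parent of $P$,
$$h1_S=(\inf_Sh)1_S+\sum_{P\subsetneq S}\bigl(\inf_Ph-\inf_{\hat P}h\bigr)1_P ,$$
and all the coefficients are nonnegative. Therefore, for any disjoint dyadic $S\subset I'$,
\begin{equation}\label{pos}
\sum_S\psi(h1_S)\le\|h\|_\infty\sum_S\psi(1_S)+C\gamma(Y,I).
\end{equation}

A \emph{cutoff for $I$} is a function $\chi$ with $0\le\chi\le1_I$ and $\Lip(\chi)\le100/|I|$.

\begin{lemma}\label{run}
Let $\FF$ be $A$-Carleson with $A\ge1$, let $L\ge1$, and let $Y$ and $V\ge0$ be integrable. There are numbers $\beta_I$, $I\in\FF$, with
$$\sum\beta_I\lesssim A^2L\,(\Def(Y)+\|V\|_1),$$
and with the following property. For each $I\in\FF$ and $j\ge0$ there are disjoint dyadic subintervals of $I'$ whose union $S_j$ satisfies $|S_j|\le2^{-j}|I'|$, and such that for every cutoff $\chi$ for $I$,
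\begin{equation}\label{coh}
\int\bigl(|(\chi Y)_j|-\re\langle(\chi Y)_j,e\rangle\bigr)+\int_{I\setminus S_j}V\le2^{j/L}\beta_I .
\end{equation}
Here $Z_j$ is obtained from $Z$ by averaging over each of these subintervals.
\end{lemma}

\begin{proof}
Treat the two systems separately. The set $\FF'=\{I':I\in\FF\}$ is $CA$-Carleson, and each member comes from at most $CA$ intervals $I$. For a suitable integer $k\approx A$, the $k$-th generation of $\FF'$ below any member covers at most half of it. Let $S_j$ be the union of the $kj$-th generation below $I'$.

For a point or a dyadic interval $P$ in $I'$, let $n_I(P)$ count the members of $\FF'$ that contain $P$ and lie strictly inside $I'$. Put
$$\beta_I=\sum_{P\subset I'}2^{-n_I(P)/kL}\df(P)+\int_{I'}2^{-n_I(x)/kL}V(x)\,dx+C\gamma(Y,I).$$
Summing geometric series gives the bound for $\sum\beta_I$. By martingale convergence,
$$\sum_S\psi(1_S)+\int_{I'\setminus S_j}\bigl(|Y|-\re\langle Y,e\rangle\bigr)=\sum_{P\subset I',\ n_I(P)<kj}\df(P),$$
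where $S$ runs over the $kj$-th generation. With \eqref{pos}, this gives \eqref{coh}.
\end{proof}

\begin{lemma}\label{rect}
Let $G=\CC\kappa$ with $NG\in L^1$. Let $X_-$ and $X_+$ be subsets of the left and right components of $4I\setminus2I$, with $|X_\pm|\ge|I|/2$. Let $\mathsf B$ be the mean, over $(a,b)\in X_-\times X_+$, of the integral of $|G|\,ds$ over the boundary of $\rho([a,b]\times[-2|I|,2|I|])$. Then
$$\|G\|_I\lesssim\mathsf B+\gamma(\kappa,4I).$$
\end{lemma}

\begin{proof}
Assume $|I|=1$, and let $\chi$ be the mean of $1_{[a,b]}$. Then $\Lip(\chi)\le2$. Averaging Cauchy's theorem and Cauchy's formula gives $|\int\chi\kappa|\lesssim\mathsf B$, and $|G-\CC(\chi\kappa)|\lesssim\mathsf B$ on $B(I)$.

The area Cauchy transform maps $L^3(B(I))$ into $C^{1/3}$. So by duality it suffices to bound $|\int\chi h\kappa|$ when $0\le h\le1$ and $h$ has bounded $C^{1/3}$ norm. Apply \eqref{pos}, with the single interval $S=(4I)'$, to $\chi h$ and to $\chi(1-h)$, and add. The result is $|\int\chi h\kappa|\le|\int\chi\kappa|+C\gamma(\kappa,4I)$.
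\end{proof}

\section{A corona decomposition}

Let $f$ and $\vp$ be as in Theorem \ref{thm2}, with $\|\vp\|_E=1$, and put $w=((|\vp_+|+|\vp_-|)1_E)\circ\rho$. Fix an integer $q$ such that
\begin{equation}\label{q}
2^q\ge8C_0^2,\qquad\text{and put }K=q+3 .
\end{equation}
A large constant $\Lambda$ will be fixed in Section 7. Until then dependence on $\Lambda$ is always displayed.

We construct a tree of open intervals $R$ and constants $c_R\in\C^n$ with $|c_R|\le2$. The root $R_0$ has $c_{R_0}=f(\infty)$. It is centered at $0$ and is so large that $E\subset\rho(R_0)$, $\|\vp\|^*_{R_0}\le1$, and $|f-f(\infty)|<\ve$ off $B(R_0)$. This is possible since $\vp=O(z^{-2})$ at infinity.

Given $R$ and $c_R$, put
$$F=f-c_R,\qquad\Psi_k=\vp\otimes F^{\otimes k},\qquad0\le k\le K,$$
and let $\kappa_k$ be the density of $\Psi_k$. Thus $|F|\le3$, $|\Psi_k|=|\vp||F|^k$ and $|\kappa_k|\lesssim w$.

Let $\Sigma=(\Sigma_0,\Sigma_1)$ be the density of $(\vp,\vp\otimes f)$, so that $\Sigma_0=\kappa_0$. If $\kappa_0(J)\ne0$, define
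$$c_J=\frac{\langle\Sigma_1(J),\Sigma_0(J)\rangle}{|\Sigma_0(J)|^2}=c_R+\frac{\langle\kappa_1(J),\kappa_0(J)\rangle}{|\kappa_0(J)|^2},$$
where $\langle u\otimes c,u'\rangle=\langle u,u'\rangle c$. An open interval $J\subset R$ with $|J|\le|R|/2$ and $\kappa_0(J)\neq0$ is a \emph{stopping interval} for $R$ if
\begin{equation}\label{stop}
\begin{gathered}
|c_J|\le2,\qquad\|\vp\|_J^*\le\Lambda|\kappa_0(J)|,\\
\|\Psi_2\|_J^*\le\Lambda\min\bigl\{|\kappa_2(J)|,\ |\kappa_0(J)|\,|c_J-c_R|^2\bigr\}.
\end{gathered}
\end{equation}
By Vitali's argument there is a disjoint family $\ch(R)$ of stopping intervals, the \emph{children} of $R$, such that
\begin{equation}\label{vitali}
\text{every stopping interval $J$ meets a child of length at least $|J|/2$.}
\end{equation}
Repeat the construction in each child $J$, with the constant $c_J$. Put
$$D_R=B(R)\setminus\bigcup_{J\in\ch(R)}B(J).$$
For every child $J$ the arc $\rho(J)$ meets $E$. So a compact subset of $\Omega$ meets only finitely many of the boxes, and the sets $D_R$ partition $B(R_0)\cap\Omega$. Define
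$$d_R=\sum_{J\in\ch(R)}|\Sigma(J)|+\int_{R\setminus\bigcup J}|\Sigma|-|\Sigma(R)|,\qquad
b_R=d_R+\int_{R\setminus\bigcup J}w+\sum_{J\in\ch(R)\cup\{R\}}\|\Psi_2\|_J^* .$$
Finally, \emph{mark} $R_0$, and inductively mark $J$ if $|c_J-c_{R'}|>\ve$, where $R'$ is its nearest marked proper ancestor.

\begin{lemma}\label{pack}
$\sum_Rb_R\le C(\Lambda)$, and $\sum_{J\text{ marked}}\|\vp\|_J^*\le C(\Lambda)\ve^{-2}$.
\end{lemma}

\begin{proof}
The sum of the $d_R$ telescopes, so $\sum d_R\le\|\Sigma\|_1\lesssim1$. For $J\ne R_0$ let $e_J=\Sigma(J)/|\Sigma(J)|$. By Lemma \ref{cut}(a) and \eqref{stop}, $|\Sigma(J)|\lesssim\Lambda|\kappa_0(J)|$. So $c_J$ and $u_J=\kappa_0(J)/|\kappa_0(J)|$ are $C(\Lambda)$-Lipschitz functions of $e_J$. For $R\ne R_0$,
$$\sum_{J\in\ch(R)}|\Sigma(J)||e_J-e_R|^2=2\sum_{J\in\ch(R)}\bigl(|\Sigma(J)|-\re\langle\Sigma(J),e_R\rangle\bigr)\le2d_R .$$
Hence
\begin{equation}\label{mart}
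\sum_{J\in\ch(R)}\|\vp\|_J^*\bigl(|c_J-c_R|^2+|u_J-u_R|^2\bigr)\le C(\Lambda)d_R .
\end{equation}
This also holds for $R_0$, with any unit vector $u_{R_0}$, because $\Sigma(R_0)=0$.

By \eqref{stop}, the norms $\|\vp\otimes(f-c_R)^{\otimes2}\|_J^*$ and $\|\vp\otimes(f-c_J)^{\otimes2}\|_J^*$ are both at most $C(\Lambda)\|\vp\|_J^*|c_J-c_R|^2$. This proves the first claim. The same proof of \eqref{mart}, applied to the tree of marked intervals, gives the second.
\end{proof}

Fix $R$. For $0\le\tau\le1$ put
$$\Phi^\tau=(\tau^2\Psi_0,\ \tau\Psi_1,\ \Psi_2,\dots,\Psi_{q+2}),$$
and let $X^\tau$ be its density. Note that $|\Phi^\tau|\approx\tau^2|\vp|+|\Psi_2|$. Let $Y^\tau$ be obtained from $X^\tau1_R$ by averaging over each child.

\begin{lemma}\label{defect}
For all $\tau$ we have $\Def(Y^\tau)+\|Y^0\|_1\le C(\Lambda)b_R$. For each child $J$ we have $\|\Phi^\tau\|_J^*\le C(\Lambda)|Y^\tau(J)|$ and $\|\vp\|_J^*\le C(\Lambda)\|\vp\|_J$.
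\end{lemma}

\begin{proof}
The last two bounds follow from \eqref{stop} and Lemma \ref{cut}(a). That lemma also gives $\|Y^0\|_1\lesssim b_R$ and $|\kappa_1(J)|^2\lesssim\|\vp\|_J^*\|\Psi_2\|_J^*$. Thus
$$|Y^\tau(J)|-\tau^2|\kappa_0(J)|\le\frac{|\kappa_1(J)|^2}{2|\kappa_0(J)|}+|Y^0(J)|\le C(\Lambda)\|\Psi_2\|_J^* .$$
Also
$$\sum_J|\kappa_0(J)|-|\kappa_0(R)|\le\tfrac12\sum_J|\kappa_0(J)||u_J-u_R|^2+\int_{R\setminus\bigcup J}|\kappa_0|.$$
Since $|Y^\tau(R)|\ge\tau^2|\kappa_0(R)|$, the bound on $\Def(Y^\tau)$ follows from \eqref{mart}.
\end{proof}

\section{The main lemma}

We keep $R$ fixed, and $J$ denotes a child of $R$. Put
$$m(I)=\inf\{\|\Phi^0-H\|_I:\ H\text{ analytic on }B(I)\}.$$
Call $I$ \emph{free} if $10^4I\subset R$ and every child meeting $10^4I$ is shorter than $|I|/10$.

\begin{lemma}\label{key}
Given $A\ge1$, there are $\Lambda$, $\eta>0$ and $L_0$ with the following property. Let $I$ be free, let $L\ge L_0$ be an integer, and let $\beta\ge0$. Assume:
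\begin{itemize}
\item[(i)] $m(32I)\le A\,m(I)$ and $\|\vp\|_{32I}\le \exp(L)\,m(I)$;
\item[(ii)] for each $\tau\in\{0\}\cup\{2^{-i}:0\le i\le3L\}$, the property in Lemma \ref{run} holds for the interval $16I$, with $Y=Y^\tau$, $V=|Y^0|$ and $\beta$ in place of $\beta_I$;
\item[(iii)] $\sum_{J\cap32I\ne\emptyset}(|J|/|I|)^{1/3}\|\Psi_2\|_J^*\le\beta$.
\end{itemize}
Then $\eta\,m(I)\le\beta$.
\end{lemma}

\begin{proof}
Normalize $|I|=m(I)=1$, and suppose $\beta<\eta$. We shall find a stopping interval that violates \eqref{vitali}. Implicit constants may depend on $A$, but not on $\Lambda$, $\eta$ or $L$. We choose $\Lambda$ first, then $\eta$, and then $L_0\ge20$ with $\exp(-L_0)\le\eta$.

Take cutoffs $\chi_1$ and $\chi$ for $16I$ with $1_I\le\chi_1\le1_{2I}$ and $1_{8I}\le\chi\le1_{16I}$. Then $\chi-\chi_1$ is also a cutoff.

\smallskip
\emph{Step 1: preliminary bounds.} Let $Z$ be any cutoff times any $Y^\tau$ from (ii). By \eqref{coh}, for all $j\ge0$,
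\begin{equation}\label{dist}
|\{Z^*>t\}|\le|S_j|+\|Z_j\|_1/t\lesssim2^{-j}+\bigl(|{\textstyle\int}Z|+\eta2^{j/L}\bigr)/t .
\end{equation}
Put $u=|\int Z|+\eta$ and take $2^j\approx t/u$. This gives $\int(Z^*)^{4/5}\lesssim u^{4/5}$. By Lemma \ref{weak}, $\NN\CC Z\lesssim u$ at some point of $I$, so
\begin{equation}\label{size}
[\CC Z]_{4I}\lesssim|{\textstyle\int}Z|+\eta .
\end{equation}
The function $\Phi^0-\CC(\chi_1Y^0)-\sum_{J\cap I\ne\emptyset}\Phi^0_J$ is analytic on $B(I)$, because its density vanishes on $I$. By Lemma \ref{cut}(d), $[\Phi^0_J]_I\lesssim|J|^{1/3}\|\Psi_2\|_J^*$. Since $m(I)=1$, (iii) and \eqref{size} imply
\begin{equation}\label{lower}
|{\textstyle\int}\chi_1Y^0|\gtrsim1 .
\end{equation}

\emph{Step 2: the choice of $\tau$.} Write $\int\chi Y^\tau=(\tau^2v_0,\tau v_1,v')$. By \eqref{lower}, and \eqref{coh} for $\tau=0$, $j=0$ and the cutoffs $\chi_1$ and $\chi-\chi_1$, we have $|v'|\gtrsim1$.

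By Lemma \ref{cut}(a), averaging $\kappa_k$ over $J$ changes $\int\chi\kappa_k$ by $O(|J|\,\|\Psi_k\|_J^*)$. So \eqref{flux}, (i) and (iii) give $|v'|\lesssim1$. In the same way, using Lemma \ref{defect} and H\"older's inequality over the disjoint boxes $B(J)$,
$$|v_0|+|v_1|\lesssim\|\vp\|_{32I}+C(\Lambda)\sum_{J\subset32I}|J|\,\|\vp\|_J\le C(\Lambda)\|\vp\|_{32I}.$$
For $L_0$ large it follows that $|v_0|+|v_1|\le2^{3L}$.

Let $\tau$ be the largest number $2^{-i}$, $0\le i\le3L$, with $\tau^2|v_0|+\tau|v_1|\le1$. Write $\Phi,X,Y$ for $\Phi^\tau,X^\tau,Y^\tau$, and put $Z=\chi Y$. Then $|\int Z|\approx1$. The unit vector $e=(e_0,e_1,e')$ of \eqref{coh} is within $C\eta^{1/2}$ of the direction of $\int Z$. Hence
\begin{equation}\label{bal}
|e'|\gtrsim1,\qquad\text{and either }\tau=1\text{ or }|e_0|+|e_1|\gtrsim1 .
\end{equation}
Put $\mu=\re\langle Z,e\rangle$ and $Z^\perp=Z-\mu e$.

\smallskip
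\emph{Step 3: an exceptional set.} Let $\lambda=\exp(2L)$, so that $\lambda^{1/L}\approx1$. Fix $j_0$ with $2^{j_0}\approx\lambda$, and put
$$\Xi=\sum_{J\cap4I\ne\emptyset}|J|^{-1}\|\Phi\|_J^*\,\xi_J .$$
Let $U$ be the union of the open sets
$$\{\NN\CC Z>\lambda\},\qquad\{\NN\CC Z^\perp>\eta^{1/2}\lambda\},\qquad\{\Xi>\eta^{1/2}\lambda\},$$
and of the open doubles of the intervals making up $S_{j_0}$. We claim that
\begin{equation}\label{U}
|U|\lesssim1/\lambda .
\end{equation}

For $t\ge1$ take $2^j\approx t^2$. Then \eqref{dist} gives $|\{Z^*>t\}|\lesssim t^{-1+2/L}$. Also $|Z_j^\perp|^2\le2|Z_j|(|Z_j|-\mu_j)$, so $\|Z_j^\perp\|_1\lesssim\eta^{1/2}2^{j/L}$ and
$$|\{(Z^\perp)^*>t\}|\lesssim t^{-2}+\eta^{1/2}t^{-1+2/L}.$$
By Lemma \ref{weak}, the first two sets have measure $\lesssim\lambda^{-1}+\eta^{-1}\lambda^{-2}\log\lambda\lesssim\lambda^{-1}$.

Since $|e'|\gtrsim1$, we have $|Z|\lesssim|Y^0|+(|Z|-\mu)$ pointwise. So by \eqref{coh},
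\begin{equation}\label{conc}
\int_{\R\setminus S_j}|Z|\lesssim\eta2^{j/L}.
\end{equation}
With $2^j\approx t^2$ it follows that, for $t\ge\lambda$,
$$\int_{\{|Z|\le t\}}|Z|\lesssim t\,|S_j|+\eta2^{j/L}\lesssim\eta(t/\lambda)^{2/L}.$$
On a child $J$ meeting $4I$, $|Z|$ has a constant value $z_J$. By Lemmas \ref{cut}(a) and \ref{defect},
\begin{equation}\label{zJ}
c\,z_J\le|J|^{-1}\|\Phi\|_J^*\le C(\Lambda)z_J .
\end{equation}
Write $\Xi=\Xi_1+\Xi_2$, where $\Xi_1$ contains the terms with $z_J\le\lambda$. Then
$$\int\Xi_1\le C(\Lambda)\eta,\qquad\int\Xi_2^{4/5}\le C(\Lambda)\sum_{i\ge0}(2^i\lambda)^{-1/5}\eta2^{2i/L}\le C(\Lambda)\eta\lambda^{-1/5}.$$
So the third set has measure at most $C(\Lambda)\eta^{1/2}/\lambda\le1/\lambda$. This proves \eqref{U}.

The function $H=\Phi-\CC Z-\sum_{J\cap4I\ne\emptyset}\Phi_J$ is analytic on $B(4I)$. By (i), \eqref{size}, and Lemma \ref{cut}(d) at a point of $I\setminus U$, we have $[H]_{4I}\lesssim\exp(L)+\eta^{1/2}\lambda$. Hence $|H|\lesssim\eta^{1/2}\lambda$ on $B(3I)$. Using Lemma \ref{cut}(d) again, we get
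\begin{equation}\label{close}
[\Phi-\CC Z]_P\lesssim\eta^{1/2}\lambda
\end{equation}
for every interval $P\subset3I$ that lies in no child and satisfies $\overline P\not\subset U$.

\smallskip
\emph{Step 4: an interval carrying mass.} Let $U'$ be the union of the components of $U$ that meet $2I$. By \eqref{lower}, \eqref{coh} and \eqref{conc},
$$\int_{U'}\chi_1\mu=\int_U\chi_1\mu\ge c-C\eta .$$
Each interval making up $S_{j_0}$ lies in $U'$ or misses it. So \eqref{coh} for $\chi-\chi_1$ gives $\int_{U'}(1-\chi_1)\mu\ge-C\eta$. By \eqref{U}, some component $P_1$ of $U'$ therefore satisfies
$$|Z(P_1)|\gtrsim\lambda|P_1| .$$
We have $10^6P_1\subset3I$. The endpoints of $P_1$ are not in $U$, so $\|\CC Z\|^*_{P_1}\lesssim\lambda|P_1|$. By Lemma \ref{cut}(a) with $r$ small, $[\CC Z]_{P_1}\gtrsim\lambda$.

If $\overline J$ contains an endpoint of $P_1$, then \eqref{zJ} and $\xi_J\ge1$ give
\begin{equation}\label{light}
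z_J\lesssim|J|^{-1}\|\Phi\|_J^*\le\eta^{1/2}\lambda .
\end{equation}
Hence $P_1$ lies in no child, and \eqref{close} gives $[\Phi]_{P_1}\gtrsim\lambda$. It follows that
\begin{equation}\label{short}
\text{every child meeting $P_1$ is shorter than $|P_1|/10$.}
\end{equation}
Indeed, a longer child would have an endpoint in $\overline{P_1}$, and Lemma \ref{cut}(c) would give $[\Phi]_{P_1}\lesssim\eta^{1/2}\lambda$.

Remove from $P_1$ the closures of the children, at most two, that contain an endpoint of $P_1$. Call the remaining interval $P_2$. Then $|P_2|\ge\frac45|P_1|$ and $X(P_2)=Z(P_2)$. Let $\Pi$ be the orthogonal projection onto $(\C e)^\perp$. We claim that
\begin{equation}\label{P2}
|X(P_2)|\gtrsim\lambda|P_2|,\qquad\|\Phi\|^*_{P_2}\lesssim\lambda|P_2|,\qquad\|\Pi\Phi\|^*_{P_2}\lesssim\eta^{1/2}\lambda|P_2| .
\end{equation}
The first bound follows from \eqref{light}. For the others, let $|P|\le10^5|P_2|$, and let $\overline P$ contain an endpoint $a$ of $P_2$. If $a$ is an endpoint of a removed child $J$ and $|P|<|J|$, then \eqref{light} gives
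$$(|P_2|/|P|)^{1/3}\|\Phi\|_P\le(|P_2|/|J|)^{1/3}\|\Phi\|_J^*\le\eta^{1/2}\lambda|P_2| .$$
In all other cases $3P$ contains an endpoint of $P_1$ and lies in no child. Since $\Pi\CC Z=\Pi\CC Z^\perp$, \eqref{close} then gives $[\Phi]_{3P}\lesssim\lambda$ and $[\Pi\Phi]_{3P}\lesssim\eta^{1/2}\lambda$. This proves \eqref{P2}.

\smallskip
\emph{Step 5: $P_2$ is a stopping interval.} By \eqref{P2} and Lemma \ref{cut}(a), we have $\|\Phi\|_{P_2}\gtrsim\lambda|P_2|$ and $|\Pi X(P_2)|\lesssim\eta^{1/2}|X(P_2)|$. So there is a point $z$ with $\Phi(z)\ne0$ and $|\Pi\Phi(z)|\lesssim\eta^{1/2}|\Phi(z)|$. The complex lines spanned by $e$, $\Phi(z)$ and $X(P_2)$ are thus within $C\eta^{1/2}$ of each other.

Let $s=|F(z)|\le3$. The components of $\Phi(z)$ have lengths
$$|\vp(z)|\,(\tau^2,\ \tau s,\ s^2,\dots,s^{q+2}),$$
so \eqref{bal} forces $s\approx\tau$. Therefore
$$\tau^2|\kappa_0(P_2)|\approx|\kappa_2(P_2)|\approx\lambda|P_2|,\qquad c_{P_2}-c_R=F(z)+O(\eta^{1/2}\tau).$$
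In particular $|c_{P_2}|\le|f(z)|+C\eta^{1/2}\le2$ and $|c_{P_2}-c_R|\approx\tau$. By \eqref{P2}, also
$$\tau^2\|\vp\|^*_{P_2}+\|\Psi_2\|^*_{P_2}\lesssim\lambda|P_2| .$$
These constants do not depend on $\Lambda$. Hence, if $\Lambda$ was chosen large enough, $P_2$ satisfies \eqref{stop}. Now \eqref{vitali} contradicts \eqref{short}.
\end{proof}

\section{Proof of Theorem 1.2}

We fix $\Lambda$ by Lemma \ref{key}, with the constant $A$ of \eqref{doub} below. That constant does not depend on $\Lambda$.

\begin{proposition}\label{prop}
$\sum_R\bigl\|N\bigl(|\vp|\,|f-c_R|^K1_{D_R}\bigr)\bigr\|_1\lesssim1$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to two-sided intervals.} Fix $R$, and put
$$G=(\Psi_K)_R-\sum_{J\in\ch(R)}(\Psi_K)_J=\CC\kappa,\qquad V=C_1\sum_{J\in\ch(R)\cup\{R\}}|J|^{-1}\|\Psi_K\|_J^*\,\xi_J .$$
Then $\|\kappa\|_1+\|V\|_1\lesssim b_R$. For $C_1$ large, Lemma \ref{cut}(b) shows that both maximal functions of $G-\Psi_K1_{D_R}$ are at most $V/10$. In particular $\NN G\in L^1$. Let $\FF_R$ be the family given by Lemma \ref{two}. Then
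\begin{equation}\label{red}
\|N(\Psi_K1_{D_R})\|_1\lesssim b_R+\sum_{Q\in\FF_R}\lambda_Q|Q| .
\end{equation}

Fix $Q\in\FF_R$ and write $\lambda=\lambda_Q$. Then $|\Psi_K|1_{D_R}>\lambda/2$ somewhere on each of $W_Q^\pm$. Suppose $W_Q$ met $\partial B(J)$ for some $J\in\ch(R)\cup\{R\}$. Then $\overline Q$ would meet $\partial J$ and $|Q|\le2|J|$, so Lemma \ref{cut}(c) would give $\sup_{W_Q}|\Psi_K|\le C\lambda/C_1$. This is impossible for $C_1$ large.

Hence $W_Q\subset D_R$. In particular $Q\subset R$, $Q$ lies in no child, and the families $\FF_R$ are pairwise disjoint. Using Lemma \ref{cut}(d) as well, we have
\begin{equation}\label{Q}
\osc_{W_Q}\Psi_K>\lambda/2,\qquad[\Psi_K]_I\lesssim\lambda\quad\text{whenever }Q\subset I\subset R .
\end{equation}
Choose points $z_\pm\in W_Q^\pm$ with $|\Psi_K(z_\pm)|\approx\lambda$. Let $z_0$ be the one at which $|F|$ is smaller, and put $s=|F(z_0)|\in(0,3]$.

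Let $d_1\ge0$ be the first integer such that $2^{d_1}Q$ is not free. Put
$$m_d=m(2^dQ)\ \ (0\le d<d_1),\qquad m_{d_1}=\|\Psi_2\|_{10^4\cdot2^{d_1}Q},\qquad T=\max_{0\le d\le d_1}2^{-qd}m_d .$$

\emph{Step 2: we prove that}
\begin{equation}\label{gain}
\lambda|Q|\lesssim sT .
\end{equation}
Assume $|Q|=1$, and put $u=\lambda s^{2-K}\approx|\Psi_2(z_0)|$. Since $K=q+3$, \eqref{gain} says $s^qu\lesssim T$. Suppose instead that $T\le\theta s^qu$. Here $t$ will be a large power of $2$, and $\theta$ will be small depending on $t$.

Choose $d'=d'(t)$ so that $B(2^{d'}Q)\supset4\Delta$, where $\Delta$ is a disc centered at $z_0$ that contains $B(tQ)$. If $d_1\le d'$, then $T\ge c_t\|\Psi_2\|_{3Q}\ge c_tu$, a contradiction. So $d_1>d'$.

The function
$$G_0=\Psi_2\otimes(F-F(z_0))^{\otimes q}$$
is the image of $\Phi^0$ under a constant linear map of bounded norm. So there are $H_d$, analytic on $B(2^dQ)$, with $H_{d_1}=0$ and $\|G_0-H_d\|_{2^dQ}\lesssim2^{qd}T$. By Cauchy's estimates, for $d'\le d<d_1$,
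$$|(H_d-H_{d+1})^{(q)}|\le C_t2^{-d}T\quad\text{on }\Delta .$$
Summing gives $|H_{d'}^{(q)}|\le C_tT$ on $\Delta$. Since $G_0$ vanishes to order $q$ at $z_0$, the derivatives of $H_{d'}$ of lower order at $z_0$ are those of $H_{d'}-G_0$, and they are also at most $C_tT$. Thus $|H_{d'}|\le C_tT$ on $\Delta$, and
\begin{equation}\label{G0}
[G_0]_{tQ}\le C_tT\le C_t\theta s^qu .
\end{equation}

At each point either $|F|\ge s/2$ or $|F-F(z_0)|\ge s/2$. Hence
$$|\Psi_2|\lesssim s^{2-K}|\Psi_K|+s^{-q}|G_0| .$$
By \eqref{Q} and \eqref{G0}, $[\Psi_2]_{tQ}\le(C+C_t\theta)u$, with $C$ independent of $t$. Also $m(tQ)\le C_t\theta u$. Comparing $\Psi_2$ with a function analytic on $B(tQ)$ gives
$$\osc_{W_Q}\Psi_2\le(C/t+C_t\theta)u .$$
So $|\Psi_2|\approx u$ on $W_Q$, and then \eqref{G0} gives $|F-F(z_0)|\le C_t\theta^{1/q}s$ there. Consequently $\osc_{W_Q}\Psi_K\le(C/t+C_t\theta^{1/q})\lambda$. This contradicts \eqref{Q} and proves \eqref{gain}.

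\smallskip
\emph{Step 3: the dominant scale.} Let $d=d(Q)$ attain the maximum defining $T$, let $I=2^dQ$, and define $i=i(Q)\ge0$ by $2^{-i-1}<s/3\le2^{-i}$. By \eqref{gain},
\begin{equation}\label{pay}
\lambda|Q|\lesssim2^{-i}2^{-qd}m_d .
\end{equation}

Suppose $d=d_1$. Then the closure of $10^4I$ contains an endpoint of some $J\in\ch(R)\cup\{R\}$ with $|J|\ge|I|/10$. So $m_d\lesssim(|I|/|J|)^{1/3}\|\Psi_2\|_J^*$. Given $J$, $d$ and $|I|$, there are $O(2^d)$ such $Q$. Hence these $Q$ contribute $O(b_R)$ to \eqref{red}.

From now on $d<d_1$, so that $I$ is free and $m_d=m(I)$. By the maximality of $d$,
\begin{equation}\label{doub}
m(32I)\le C\,m_{\min(d+5,d_1)}\le A\,m(I),\qquad A=C2^{5q}.
\end{equation}

\emph{Step 4: a bound for $\vp$.} The function $v=\log(3/|F|)$ is nonnegative and superharmonic in $D_+$ and in $D_-$. By the choice of $z_0$, on \emph{both} sides $v_Q\le1+i$.

At most four dyadic intervals of length $64|I|$ have closures meeting $\overline{128I}$. Their regions $W^\pm$ are joined to $W_Q^\pm$ by chains of $d+C$ touching regions. Apply Lemma \ref{minmod}(a) along these chains, and Lemma \ref{minmod}(b) inside these intervals. We obtain sets $X_\pm$ as in Lemma \ref{rect} for the interval $32I$, with the following property. On both sides,
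$$v_{Q'}\lesssim C_0^{\,d}(1+i)$$
for those large intervals $Q'$, and for every smaller dyadic $Q'$ that meets $X_-\cup X_+$.

For such a $Q'$, let $\Delta$ be the disc of radius $c|Q'|$ centered at $z\in W_{Q'}$. Since $\log|\vp|$ is subharmonic,
$$\log|\vp(z)|\le\fint_\Delta\log|\Psi_K|+K\fint_\Delta v .$$
So $\sup_{W_{Q'}}|\vp|\le\exp(L')[\Psi_K]_{3Q'}$, where $L'=CC_0^{\,d}(1+i)$. By H\"older's inequality and \eqref{Q}, for each length $\ell$,
$$\sum_{|Q'|=\ell}|Q'|^2[\Psi_K]_{3Q'}\lesssim(\ell/|I|)^{1/3}|I|^2[\Psi_K]_{10^3I}\lesssim(\ell/|I|)^{1/3}|I|^2\lambda .$$
The regions $W_{Q'}$ cover the boundaries of the rectangles in Lemma \ref{rect}, apart from their points on $\Gamma$. Summing over $\ell$ gives $\mathsf B\lesssim\exp(L')\lambda|I|$. By \eqref{pay}, $\lambda|I|\lesssim m(I)$. Hence
\begin{equation}\label{phi}
\|\vp\|_{32I}\lesssim\exp(L')\,m(I)+\gamma(\kappa_0,128I).
\end{equation}

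\emph{Step 5: summation.} First consider those $Q$ with $m(I)\le\gamma(\kappa_0,128I)$. For fixed $d$, the sum of $\gamma(\kappa_0,128\cdot2^dQ)$ over all dyadic $Q$ is $O(2^d\|\kappa_0\|_1)$. The families $\FF_R$ are disjoint. So by \eqref{pay} these $Q$ contribute $O(1)$ to the sum of \eqref{red} over all $R$.

For the remaining $Q\in\FF_R$ with given $d$ and $i$, \eqref{doub} and \eqref{phi} give hypothesis (i) of Lemma \ref{key}, with an integer $L\approx C_0^{\,d}(1+i)$, $L\ge L_0$. The intervals $16I$ form a $C2^d$-Carleson family. Apply Lemma \ref{run} to it for each of the $3L+2$ values of $\tau$. Let $\beta(Q)$ be the sum of the resulting numbers and the left side of (iii). By Lemmas \ref{key} and \ref{defect},
$$\sum_Qm(I)\lesssim\sum_Q\beta(Q)\lesssim4^dL^2b_R .$$
By \eqref{pay} and \eqref{q}, these $Q$ contribute at most
$$C\sum_{d,i\ge0}2^{-i}2^{-qd}4^dC_0^{2d}(1+i)^2\,b_R\lesssim b_R$$
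to \eqref{red}. Since $\sum b_R\lesssim1$ by Lemma \ref{pack}, the proposition follows.
\end{proof}

We now construct $g$. Since $\Gamma$ is uniformly rectifiable, the $\ve$-approximation theorem of [HMM] gives a smooth $g_0$ on $\C\setminus\Gamma$ with $|g_0-f|<\ve$ and $\int_{B(I)}|\nabla g_0|\,dA\le C_\ve|I|$ for all $I$. Put $\mathfrak m=|\nabla g_0|\,dA+ds|_{\Gamma\setminus E}$.

For $z\in B(R_0)\cap\Omega$ let $c(z)=c_J$, where $J$ is the smallest marked interval with $z\in B(J)$. Off $B(R_0)$ let $c(z)=f(\infty)$. Then $|c-c_R|\le\ve$ on $D_R$. Take a smooth $\zeta:[0,\infty)\to[0,1]$ that is $0$ on $[0,3]$ and $1$ on $[4,\infty)$, and define
$$g_1=c+\zeta(|g_0-c|/\ve)\,(g_0-c).$$
Then $|g_1-f|\le5\ve$, and $g_1=c$ wherever $|f-c|<2\ve$. In particular $g_1$ is constant off $B(R_0)$.

The function $g_1$ is locally of bounded variation in $\Omega$. It has bounded jumps across the boundaries of the marked boxes, and across the part of $\Gamma\setminus E$ where $|f-c|\ge2\ve$. On $D_R$, the inequality $|f-c|\ge2\ve$ implies $|f-c_R|\ge\ve$. Therefore
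$$\int_\Omega|\vp|\,d|\nabla g_1|\lesssim\sum_{J\text{ marked}}\int_{\partial B(J)}|\vp|\,ds+\ve^{-K}\sum_R\int_{D_R}|\vp|\,|f-c_R|^K\,d\mathfrak m .$$
The first sum is at most $C_\ve$, by Lemmas \ref{cut}(b) and \ref{pack}. The second is at most $C_\ve$, by Carleson's embedding inequality and Proposition \ref{prop}.

Since $|\vp|$ and $f$ are continuous on $\Omega$, mollifying $g_1$ with a locally finite partition of unity gives $g\in C^\infty(\Omega)$ with $|g-f|<6\ve$ and $\int|\vp||\nabla g|\,dA\le C_\ve$. Replacing $\ve$ by $\ve/6$ proves Theorem \ref{thm2}, and with it Theorem \ref{thm1}. \qed

\end{document}
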